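\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent\textbf{Proof: }}{\ $\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Configuration Space Counts and a Closed Formula for a Rational Associator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a closed combinatorial formula for an even rational associator in the algebra of chord diagrams on three strands, by counting graphs with almost vertical edges.
\end{abstract}

{\small \tableofcontents}

\section{Introduction}

Drinfeld's associators \cite{Dr} underlie the combinatorial constructions of universal Vassiliev invariants, see \cite{BN2}, \cite{LM2}. Those that can be written down involve periods: multiple zeta values in \cite{LM1}, and configuration space integrals in \cite{Po2} and \cite{AT}. Drinfeld proved that rational associators exist. Bar-Natan \cite{BN2} computes one degree by degree, solving linear equations and making choices at each step. Closed rational formulas are known in the metabelian quotient \cite{Ku} and for $gl(1|1)$ \cite{Li}, and a partly conjectural approach is described in \cite{Br}. Ohtsuki's problem list \cite[Section 3]{Oh} asks for a direct combinatorial presentation of an associator for chord diagrams, in particular of a rational one. As far as we know, none has been given.

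Here we give one. It has the form
\[
\Phi=\sum_\Gamma \pm\frac{[\Gamma]}{8^{E}\,E!},
\]
where $\Gamma$ runs over unitrivalent graphs whose $E$ edges are numbered and signed. Whether a graph occurs, its sign, and the order of its legs are read off from the leading terms of determinants attached to that graph alone. There is no recursion, no integration and no choice. The formula is Definition \ref{def:Phi} and the main result is Theorem \ref{thm:main}.

We start from an idea of Andersen and Mattes \cite{AM}. In the integrals of Bott and Taubes \cite{BT} they replace the Gauss form by a Thom form that sees only almost vertical chords. We shrink the Thom form to a point mass and give each edge its own almost vertical direction, infinitely closer to the vertical than those of the preceding edges. For parallel strands the integrals then become systems of linear equations. The outcome depends only on the order of the edges, and this is why a rational count can satisfy the nonlinear pentagon and hexagon equations exactly. No theorem of \cite{AM} is used.

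The closest earlier work is Poirier's connection for braids \cite{Po2}, surveyed in \cite{Le1} and extended to other propagators in \cite{Le2}. Our holonomy is a discrete version of his. Counting graphs with prescribed edge directions is due to D.~Thurston \cite{Th} and Poirier \cite{Po1}, who proved the rationality of the link invariant in this way. We also borrow Poirier's device of unused edge labels. The cancellation of faces follows \cite{Ko}, \cite{BT} and \cite{AF}, and square-zero parameters on walls are used as in \cite{GPS}. The identity $\omega\wedge\omega=0$ in Section \ref{sec:twist} is due to Balduf and Gaiotto \cite{BG}, see also \cite{BH}. We prove all of these steps in the form in which we need them.

We should be clear about the meaning of ``associator''. As in \cite{LM2} and \cite{Oh}, it is an element of the full algebra of chord diagrams on three strands. This suffices for link invariants and for the quantization of Lie algebras with an invariant metric. We do not claim that $\Phi$ can be written with horizontal chords only, and we do not solve that more restrictive version of the problem.

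\section{Diagrams on parallel strands}

Standard facts about Jacobi diagrams can be found in \cite{BN1}, \cite{BN2}. Let $\A(n)$ be the completed $\Q$-algebra of Jacobi diagrams on $n$ upward strands, modulo AS, IHX and STU. Every component of a diagram has a leg. A diagram with $T$ trivalent vertices and $U$ legs has degree $d=(T+U)/2$, and its number of edges is
\[
E=d+T=3d-U .
\]
The product $xy$ is $x$ on top of $y$. Our signs are as follows.

\begin{itemize}
\item[STU:] Let a vertex with cyclic order $(e,\alpha,\beta)$ be joined to a leg by $e$. The diagram equals $[\beta\text{ below }\alpha]-[\alpha\text{ below }\beta]$.
\item[IHX:] $[12|34]+[13|42]+[14|23]=0$, where in $[\alpha\beta|\gamma\delta]$ an edge $e$ joins vertices with cyclic orders $(e,\alpha,\beta)$ and $(e,\gamma,\delta)$.
\end{itemize}

Superscripts denote relabelling and doubling of strands, as in $x^{12,3}$. The chord in $\A(2)$ is $t$. The element $t^{1,2}$ commutes with $t^{1,3}+t^{2,3}$, and the sum of all three is central in $\A(3)$.

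\begin{definition}
An \emph{associator} is a group-like $\Phi\in\A(3)$ which becomes $1$ when any strand is deleted, has $\Phi^{3,2,1}=\Phi^{-1}$, and satisfies
\begin{align}
\Phi^{1,2,34}\Phi^{12,3,4}&=\Phi^{2,3,4}\Phi^{1,23,4}\Phi^{1,2,3},\label{pent}\\
R^{12,3}&=\Phi^{3,1,2}R^{1,3}(\Phi^{1,3,2})^{-1}R^{2,3}\Phi^{1,2,3},\label{hex1}\\
R^{1,23}&=(\Phi^{2,3,1})^{-1}R^{1,3}\Phi^{2,1,3}R^{1,2}(\Phi^{1,2,3})^{-1}\label{hex2}
\end{align}
with $R=e^{t/2}$. It is \emph{even} if it vanishes in odd degrees.
\end{definition}

Let $x\mapsto\bar x$ be multiplication by $(-1)^d$. Let $S$ be the anti-automorphism which reverses the order of the legs on every strand and multiplies by $(-1)^U$. Define $\pi:\A(2)\to\A(1)$ by applying this reversal, with its sign, to the first strand only and then placing that strand on top of the second. A diagram occupying an interval of a strand can be slid along the strand. Hence $\A(1)$ is commutative and $\pi$ is an algebra homomorphism.

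\begin{lemma}\label{lem:cocycle}
Let $\rho\in\A(2)$ be homogeneous of positive degree. If
\[
\rho^{2,1}=\rho=S\rho,\qquad \rho^{1,2}+\rho^{12,3}=\rho^{2,3}+\rho^{1,23},\qquad \pi(\rho)=0,
\]
then $\rho=0$.
\end{lemma}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt isomorphism, regard $\rho=\rho(x,y)$ as a combination of graphs with unordered legs coloured $x$ and $y$. Doubling is the substitution $x\mapsto x+y$. Consider the part with $k$ legs, and let $L(x;z)$ be the part of $\rho(x,z)$ linear in $z$.

Take the terms linear in $z$ in
\[
\rho(x,y)+\rho(x+y,z)=\rho(y,z)+\rho(x,y+z)
\]
and put $z=y$. This shows that $\rho$, with each graph weighted by its number of $y$-legs, is $L(x+y;y)-L(y;y)$. Adding the same identity with $x$ and $y$ exchanged gives
\[
k\rho=L(x+y;x+y)-L(x;x)-L(y;y).
\]
Thus $\rho=f^{12}-f^1-f^2$ for some $f\in\A(1)$. Replacing $f$ by $(f+Sf)/2$, we may assume $Sf=f$. Since $\pi(f^{12})=0$, we get $0=\pi(\rho)=-2f$.
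\end{proof}

\section{Configuration spaces}

\subsection{Definition and basic properties}

Fix positive integers $N$ and $M$. For each \emph{label} $k\in\{1,\dots,N\}$ fix a set $V_k$ of $M$ vectors of the form $(1,s,u)\in\R^3$. We assume that, whenever one vector is chosen from each $V_k$, the resulting $2N$ slopes $s,u$ are algebraically independent over $\Q$.

In Sections 3 and 4, a \emph{graph} $\Gamma$ is a unitrivalent graph without loops, with a leg in each component, together with the following data:
\begin{itemize}
\item a colour in $\{1,\dots,n\}$ for each leg;
\item pairwise distinct labels on the edges;
\item a direction $v_e=(1,s_e,u_e)\in V_k$ for the edge $e$ with label $k$.
\end{itemize}
There are finitely many graphs up to isomorphism. We also choose edge orientations and cyclic orders at the trivalent vertices, but these are not part of the data.

Let $P=(\R^2)^n$, and let $P^o\subset P$ consist of the $n$-tuples of distinct points. For $p\in P$ the $i$th strand is $\{p_i\}\times\R$. Let $Y\cong\R^{2E}$ be the space of heights of the legs and positions of the trivalent vertices. A point $(p,c)\in P\oplus Y$ places all vertices in $\R^3$, each leg lying on the strand of its colour. Write $c_e=(x_e,y_e,z_e)$ for the vector from the tail to the head of $e$. Define a linear map
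\[
F:P\oplus Y\to\R^{2E},\qquad F_e=(y_e-s_ex_e,\ z_e-u_ex_e).
\]

\begin{definition}
A \emph{realization} of $\Gamma$ is a point of $\ker F$, so that $c_e=x_ev_e$ for all $e$. An edge is \emph{collapsed} if $x_e=0$. The realization is \emph{nondegenerate} if $p\in P^o$, no edge is collapsed, and legs of the same colour have distinct heights. It then orders the legs and defines a class $[\Gamma,c]\in\A(n)$. A graph is \emph{regular} if it has a nondegenerate realization.
\end{definition}

Let $\partial\in Y$ be the vertical translation of all vertices, and put $K_\Gamma=\ker F/\R\partial$. The next lemma is the only transversality statement we need.

\begin{lemma}\label{lem:trans}
Let $V\subset P\oplus Y$ be a subspace defined over $\Q$, and let $\mathcal E$ be a set of edges. Suppose that at some point of $V$ we have $F_e=0$ and $x_e\ne0$ for all $e\in\mathcal E$. Then $(F_e)_{e\in\mathcal E}$ maps $V$ onto $\R^{2|\mathcal E|}$.
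\end{lemma}

\begin{proof}
The map $(y_e/x_e,z_e/x_e)_{e\in\mathcal E}$ is a rational map on $V$ defined over $\Q$. Its critical values lie in a proper algebraic subset defined over $\Q$, so $(s_e,u_e)_{e\in\mathcal E}$ is a regular value. At the given point its differential is $(F_e/x_e)_{e\in\mathcal E}$.
\end{proof}

\subsection{Diagrams and strata}

Given a realization, call two vertices equivalent if they are the ends of a collapsed edge, or if they are legs at the same point of $\R^3$. The classes of the equivalence relation so generated are the \emph{clusters}. A cluster is \emph{trivial} if it is a single vertex.

For a set $C$ of vertices, let $b(C)$ be the number of half-edges at $C$ that do not belong to an edge inside $C$. Put
\[
r(C)=b(C)-1\ \text{ if $C$ contains a leg},\qquad r(C)=b(C)-3\ \text{ otherwise}.
\]
Trivial clusters have $r=0$.

\begin{lemma}\label{lem:dim}
Let $(p,c)$ be a realization. Let $P'\ni p$ be a rational subspace of $P$ such that strands which coincide at $p$ coincide on all of $P'$. Then the realizations over $P'$ that send each cluster of $(p,c)$ to a point form a vector space of dimension
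\begin{equation}\label{dim}
\dim P'-\sum_C r(C).
\end{equation}
\end{lemma}

\begin{proof}
A cluster has one coordinate if it contains a leg and three otherwise. There are $\frac12\sum b(C)$ edges that are not collapsed. By Lemma \ref{lem:trans} they impose $\sum b(C)$ independent equations.
\end{proof}

\begin{lemma}\label{lem:types}
Let $C$ be a nontrivial cluster in some realization of a regular graph $\Gamma$.
\begin{enumerate}
\item If $\Gamma$ is connected and $C\neq\Gamma$, then $r(C)\ge0$. If equality holds, then $C$ is connected, has legs of different colours, and is left by a single edge, which starts at a trivalent vertex.
\item If $p\in P^o$, then $r(C)\geq1$. If equality holds, then $C$ has one of the following types:
\begin{itemize}
\item[(I)] two adjacent trivalent vertices;
\item[(S)] a leg and the adjacent trivalent vertex;
\item[(L)] two legs;
\item[(H)] a connected set in which each leaving edge starts at a trivalent vertex whose other two edges lie inside $C$.
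\end{itemize}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a connected set of at least two vertices whose legs, if any, have one colour. Put their strand at the origin. Apply Lemma \ref{lem:trans} to the edges inside $B$, using a nondegenerate realization of $\Gamma$. The realizations of $B$ then form a space of dimension $b(B)$. This space contains the translations and a nonconstant element. Hence
\begin{equation}\label{rigid}
b(B)\ge4\ \text{ if $B$ has no leg},\qquad b(B)\geq2\ \text{ otherwise}.
\end{equation}

A cluster without legs is connected. In a cluster with legs, every component contains a leg. Together with (\ref{rigid}) this gives (1) and the inequality in (2).

Now let $p\in P^o$ and $r(C)=1$. If $C$ is disconnected, (\ref{rigid}) forces type (L). If $C$ is connected, the edges of its legs lie inside it. Suppose that some trivalent vertex has only one edge inside $C$. Removing that vertex leaves a connected set with $b$ smaller by one. By (\ref{rigid}) this set is a single vertex, so the type is (I) or (S). If there is no such vertex, the type is (H).
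\end{proof}

We call (I), (S), (L) \emph{principal} and (H) \emph{hidden}.

\subsection{Orientations and walls}

We use the usual orientation of $Y$, as in \cite{Po1}. Its coordinates are indexed by half-edges. A leg corresponds to its height. The three half-edges at a trivalent vertex correspond, in their cyclic order, to the coordinates $x,y,z$ of that vertex. List the half-edges edge by edge, tail before head. For regular $\Gamma$ the map $F$ is onto, and we orient $K_\Gamma$ by
\[
o(P)\wedge o(Y)=\partial\wedge o(K_\Gamma)\wedge o(\R^{2E}).
\]

For connected $\Gamma$ write $o(Y)=\partial\wedge w_2\wedge\dots\wedge w_{2E}$, with the wedge of determinant one, and set
\[
\ell_\Gamma(p)=\det\bigl(F(p,0),F(0,w_2),\dots,F(0,w_{2E})\bigr).
\]
Equivalently, in the matrix of $F(0,\cdot)$ replace the column of any one leg by $F(p,0)$. A connected regular graph is called a \emph{wall graph}, and $\ker\ell_\Gamma\subset P$ is its \emph{wall}.

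\begin{lemma}\label{lem:wall}
Let $\Gamma,\Gamma_1,\dots,\Gamma_m$ be wall graphs.
\begin{enumerate}
\item The form $\ell_\Gamma$ is nonzero, and $K_\Gamma$ projects isomorphically onto the wall. If $\ell_\Gamma(\nu)>0$, then $o(P)=o(K_\Gamma)\wedge\nu$.
\item Suppose that the $\Gamma_i$ have disjoint labels and that their walls contain a subspace $J$. Let $p$ be a generic point of $J$, and let $P'\supset J$ be as in Lemma \ref{lem:dim}. Then the clusters of the realizations of the $\Gamma_i$ over $p$ satisfy
\begin{equation}\label{count}
\sum r(C)\le\dim P'-\dim J-m .
\end{equation}
\item If $p$ is rational and $\ell_\Gamma(p)=0$, then all legs of $\Gamma$ lie on strands that coincide at $p$. In particular, no wall contains a rational point of $P^o$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a realization over $p=0$ and apply (\ref{dim}) with $P'=0$. The space in question contains $\partial$, so $\sum r(C)<0$. By Lemma \ref{lem:types}(1), all of $\Gamma$ is one cluster. Hence $F(0,\cdot)$ has kernel $\R\partial$. Since $F$ is onto, the first two claims follow. For the orientation, represent $o(\R^{2E})$ by $\nu\wedge w_2\wedge\dots\wedge w_{2E}$.

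(2) Apply (\ref{dim}) to the disjoint union, with the components moved apart vertically. The space contains the realizations over $J$ and $m$ vertical translations.

(3) We may assume $p\ne0$. Take $P'=J=\R p$ in (\ref{count}). Then $\sum r(C)<0$, so $\Gamma$ is a single cluster.
\end{proof}

\section{Configuration space counts}

\subsection{The holonomy}

Let
\[
\Lambda=\Q[\varepsilon_1,\dots,\varepsilon_N]/(\varepsilon_1^2,\dots,\varepsilon_N^2),\qquad \sigma=\varepsilon_1+\dots+\varepsilon_N .
\]
Let $\varepsilon_\Gamma$ be the product of the $\varepsilon_k$ over the labels of $\Gamma$. The \emph{weight} of a nondegenerate realization is
\[
a_\Gamma=\frac{\varepsilon_\Gamma\,\sigma^{U}}{(2M)^E}\ \prod_e\sgn(x_e)\ [\Gamma,c]\ \in\A(n)\otimes\Lambda .
\]
Reversing an edge or a cyclic order changes the signs of both $a_\Gamma$ and $o(Y)$. So $K_\Gamma$, weighted by $a_\Gamma$, is a well defined chain. The weights of two graphs with a common label have product zero.

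A piecewise linear path $p(\tau)$ in $P^o$ is \emph{good} if
\begin{itemize}
\item its endpoints lie on no wall;
\item it crosses walls transversally, at nondegenerate realizations;
\item any two wall graphs crossed at the same time have a common label.
\end{itemize}
Generic paths are good, by (\ref{count}) with $P'=P$ and $J$ a wall. Paths with rational vertices are good as well. To see this, use Lemma \ref{lem:wall}(3), and use (\ref{count}) with $P'$ the span of a segment and $J$ the line through a crossing point.

\begin{definition}
The \emph{holonomy} of a good path is
\[
Z=\prod\bigl(1+\sgn\ell_\Gamma(\dot p)\;a_\Gamma\bigr),
\]
taken over all crossings of walls, with later factors on the left.
\end{definition}

Simultaneous factors commute, and $Z$ is unchanged by small perturbations of the path. It does not depend on the auxiliary orientations. It is invariant under translations and positive dilations of $\R^2$.

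\subsection{Variation on principal and hidden faces}

A \emph{face} is a pair $(\Gamma,C)$, with $\Gamma$ regular and possibly disconnected, such that some realization over $P^o$ has $C$ as its only nontrivial cluster and $r(C)=1$. Let $G=\Gamma/C$ be the contracted graph with its labels and directions. Its realizations modulo $\partial$ form a hyperplane $K_G\subset K_\Gamma$.

Let $X_0\subset X=P\oplus Y$ be the subspace on which $C$ is a point. It depends only on $G$, and we fix an orientation of it. Orient $X_C=X/X_0$ by $o(X)=o(X_C)\wedge o(X_0)$. If there are $j$ edges inside $C$, then $\dim X_C=2j+1$, and their equations give a surjection $F_C:X_C\to\R^{2j}$. Let $\xi$ span its kernel, with
\[
o(X_C)=\xi\wedge o(\R^{2j}).
\]
Then $K_\Gamma/K_G=\R\xi$, and $o(K_\Gamma)=\xi\wedge o(K_G)$ for an orientation of $K_G$ that depends only on $G$. The coefficient of $K_G$ in the boundary of the weighted chain $K_\Gamma$ is therefore
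\begin{equation}\label{jump}
(a_\Gamma\text{ on the side }-\xi)-(a_\Gamma\text{ on the side }\xi).
\end{equation}

We also need a converse. Suppose that $G$ has a nondegenerate realization, and let $\Gamma$ be any graph with $\Gamma/C=G$. Suppose that $F_C$ is onto and that $\xi$ has no collapsed edge and no coinciding legs. The equations of $G$ are independent on $X_0$ by Lemma \ref{lem:trans}. So the realization can be deformed in the direction $\xi$, and $\Gamma$ is regular.

\begin{proposition}\label{prop:faces}
At a nondegenerate realization of $G$, the coefficients (\ref{jump}) of all faces with $\Gamma/C=G$ add up to zero.
\end{proposition}

\begin{proof}
We use the same auxiliary orientations outside $C$ for all these faces.

\emph{Type (H).} Let $m\in C$ be the vertex at which the leaving edge of smallest label starts. Orient its other two edges as $m'\to m\to m''$. Exchange their labels and directions to obtain $\Gamma'$. The involution
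\begin{equation}\label{invol}
c(m)\mapsto c(m')+c(m'')-c(m)
\end{equation}
of $X_C$ has determinant $-1$. It exchanges the two edge vectors and moves no leg. It therefore carries $F_C$ for $\Gamma$ to $F_C$ for $\Gamma'$, sends $\xi$ to $-\xi'$, and preserves the weights. So $(\Gamma',C)$ is a face, and the two coefficients cancel.

\emph{Type (I).} Number the half-edges at the four-valent vertex of $G$ by $1,2,3,4$. Fix the label and direction of the inner edge $e$, whose half-edges are $e^-,e^+$. All three graphs $[12|34]$, $[13|42]$, $[14|23]$ give faces. The three orderings $\alpha\beta\gamma\delta$ are even, and
\[
e^-\wedge e^+\wedge\alpha\wedge\beta\wedge\gamma\wedge\delta=(e^-\wedge\alpha\wedge\beta)\wedge(e^+\wedge\gamma\wedge\delta).
\]
Hence $X_C$, its orientation and $F_C$ are the same for the three graphs. Their coefficients cancel by IHX.

\emph{Types (L) and (S).} Here $G$ has a vertex on a strand, with two half-edges $\alpha,\beta$. Let $\partial_0\in X_0$ raise this vertex. We suppress a common sign and the common part of the weights.

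For (L), we have $\alpha\wedge\beta=-\beta\wedge\partial_0$. So $\xi$ lowers $\beta$, and (\ref{jump}) equals
\[
\sigma\,\bigl([\alpha\text{ below }\beta]-[\beta\text{ below }\alpha]\bigr).
\]
The factor $\sigma$ appears because this graph has one more leg than those of type (S).

For (S), orient $e$ from the leg to the trivalent vertex, and give that vertex the cyclic order $(e,\alpha,\beta)$. Then
\[
e^-\wedge e^+\wedge\alpha\wedge\beta=-(e^+\wedge\alpha\wedge\beta)\wedge\partial_0,
\]
so $\xi=-v_e$. If $e$ has label $k$, then (\ref{jump}) is $2\varepsilon_k/(2M)$ times the diagram. Sum over the $M$ directions and over the unused labels. The used labels contribute zero anyway, so the result is $\sigma$ times the diagram. The total vanishes by STU.
\end{proof}

\subsection{Variation of the holonomy}

\begin{theorem}\label{thm:flat}
The holonomy of a good path depends only on its homotopy class in $P^o$ relative to the endpoints.
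\end{theorem}

\begin{proof}
Distinct walls meet, and realizations degenerate, along finitely many subspaces $J$ of codimension two. A generic homotopy meets these only at generic points. So it suffices to treat a small loop around a generic point of $J\cap P^o$. Orient the normal plane and $J$ so that $o(P)=o(J)\wedge o(\text{normal})$, and let the loop run counterclockwise. We expand its holonomy in the weights.

By (\ref{count}), no three walls with disjoint labels contain $J$. So there are no terms of order three or more.

If two walls with disjoint labels contain $J$, then (\ref{count}) shows that both realizations are nondegenerate. Their weights $a_1,a_2$ are then constant near the point. Number them so that $(\ell_1,\ell_2)$ are positive coordinates on the normal plane. Their quadratic contribution is that of $(1-a_2)(1-a_1)(1+a_2)(1+a_1)$, which is $-[a_1,a_2]$.

Let $W$ be the sum of the weighted walls. A half-wall ending on $J$ and crossed positively has boundary $-J$, by Lemma \ref{lem:wall}(1). Hence the linear term is minus the coefficient of $J$ in the boundary of $W$. By (\ref{count}) and Lemma \ref{lem:types}(2), every degeneration along $J$ is a face.

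Now sum Proposition \ref{prop:faces} over the connected $G$ for which $K_G$ projects onto $J$. The sum contains all faces of wall graphs over $J$. Its other terms are the faces of type (L) of graphs $\Gamma_1\sqcup\Gamma_2$, for pairs as above, at which a leg of $\Gamma_2$ passes a leg of $\Gamma_1$. By (\ref{dim}) these passages occur one at a time.

Let $\partial_i$ be the vertical translation of $\Gamma_i$. Representing the orientation of the target as in the proof of Lemma \ref{lem:wall}(1), once for each component, we find that $\ker F$ is oriented by $\partial_1\wedge\partial_2\wedge o(J)$. Thus
\[
o(K_{\Gamma_1\sqcup\Gamma_2})=\partial_2\wedge o(J).
\]
As $\Gamma_2$ rises from far below $\Gamma_1$ to far above it, the weight changes from $a_1a_2$ to $a_2a_1$. So the coefficients (\ref{jump}) of these faces add up to $[a_1,a_2]$.

It follows that the boundary of $W$ has coefficient $-\sum[a_1,a_2]$ along $J$. The linear term is $\sum[a_1,a_2]$, and it cancels the quadratic term.
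\end{proof}

\subsection{Colliding strands}

Let $p$ and $q$ be configurations of distinct points. Replace the point $p_i$ by the group of points $p_i+\delta q$, where $\delta>0$ is rational.

\begin{proposition}\label{prop:cable}
Let one of $p,q$ be a fixed rational configuration, and let the other run along a path with rational vertices. For all sufficiently small $\delta$ the resulting path has the following holonomy.
\begin{enumerate}
\item If $q$ moves, it is the holonomy of $q$, placed on the strands of the group.
\item If $p$ moves, it is the holonomy of $p$, with the $i$th strand replaced by parallel copies.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a wall graph \emph{inner} if all its legs lie on the group. By Lemma \ref{lem:wall}(3), no other wall contains a rational configuration $p$ with $\delta=0$. This proves (1).

In (2), inner walls are not crossed. For any other wall graph, $\ell_\Gamma$ has only simple zeros on the limiting path $\delta=0$, and they lie inside segments. For small $\delta$, the crossings are close to these zeros and have the same sign of $\ell_\Gamma(\dot p)$.

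Fix a time $\tau_0$ at which such a zero occurs. Apply (\ref{count}) with $P'$ the span of the limiting segment. It gives $\sum r(C)\le1-m$, and all $r(C)$ are nonnegative. So the graphs with a zero at $\tau_0$ pairwise share a label, and their contributions simply add. Moreover, all their nontrivial clusters at $\tau_0$ are of the kind described in Lemma \ref{lem:types}(1).

The graphs without nontrivial clusters arise as follows. Take a wall graph crossed by $p$ at $\tau_0$, and distribute its legs of colour $i$ over the group in any way. Such a distribution does not change the matrix $F(0,\cdot)$. For small $\delta$ it also preserves the signs of the $x_e$ and the order of the heights. These graphs give exactly the term claimed in (2).

It remains to cancel the other graphs. Choose the nontrivial cluster $C$ whose leaving edge has the smallest label, and let $m$ be the vertex where that edge starts. Exchange the labels and directions of the other two edges at $m$, obtaining $\Gamma'$.

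The matrix defining $\ell_\Gamma(\dot p)$ is block triangular. One square block contains the equations of the edges inside $C$, in the coordinates of $C$ modulo vertical translation. The other block belongs to $\Gamma/C$. Both are invertible, since $\ell_\Gamma(\dot p)\neq0$. The involution (\ref{invol}) reverses the sign of the first determinant, and the second block is the same for $\Gamma$ and $\Gamma'$. Thus
\[
\ell_{\Gamma'}(\dot p)=-\ell_\Gamma(\dot p).
\]

For $\delta>0$, the shape of each cluster is determined by $\delta q$ and its own equations. The shapes of $C$ in $\Gamma$ and $\Gamma'$ correspond under (\ref{invol}), and the shapes of the other clusters agree. The two realizations also have the same limit as $\delta\to0$. So for small $\delta$, the graph $\Gamma'$ is a wall graph with the same weight as $\Gamma$. The two contributions cancel.
\end{proof}

\subsection{The full twist}\label{sec:twist}

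In this section $n=2$ and $p_1=0$. We write $p$ for $p_2$, and $p^\perp$ for its counterclockwise rotation by a right angle. The following count is a discrete analogue of Poirier's two-strand anomaly, see \cite{Le1}.

\begin{proposition}\label{prop:twist}
The holonomy $Z$ of one counterclockwise turn of $p$ satisfies $\pi(Z)=\exp(\sigma^3\pi(t))$.
\end{proposition}

\begin{proof}
The algebra $\A(1)$ is commutative and the weights have square zero. Hence $\pi(Z)=\exp\kappa$, where
\[
\kappa=\sum\sgn\ell_\Gamma(p^\perp)\;\pi(a_\Gamma)
\]
is a sum over the two rays of each wall. This sum is the average of the sums obtained by keeping one vector $v_k$ from each $V_k$. So we may assume $M=1$. The chords contribute $\sigma^3\pi(t)$, because for a chord $\ell_\Gamma=y_e-s_ex_e$ and both rays count positively. We show that the rest of $\kappa$ vanishes.

\medskip
\emph{Step 1: $\kappa$ does not depend on the directions.} Two allowed systems of directions can be joined by changing one direction at a time, passing through a third system that is independent of both. So fix all $v_k$ except $v_l$.

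Consider connected graphs with an oriented edge labelled $l$, and make this edge \emph{free}. This means that we drop its two equations and its factor $\sgn x_e$. It never counts as collapsed or as lying inside a set of vertices, so its half-edges always count in $b$. Then (\ref{dim}) increases by $2$, and $K_\Gamma$ has dimension $3$ for regular $\Gamma$. The inequalities (\ref{rigid}) still hold, and every cluster has $r\ge0$. Hence the realizations with $p=0$ form a subspace of $K_\Gamma$ of dimension at most one, and every plane of degenerate realizations is a face.

Let $g:K_\Gamma\to\R^3$ be the vector of the free edge. Push all the $K_\Gamma$ forward by $g$, with weights $\pi(a_\Gamma)$. This gives a polyhedral $3$-chain in $\R^3$. At a realization with $g=v_l$, use the basis $(p,c),(p^\perp,0),w_2,\dots,w_{2E}$ of $\R^2\oplus Y/\R\partial$. It shows that the local degree of $g$ is $\sgn\ell_\Gamma(p^\perp)$. The two orientations of the free edge account for the two rays. So the multiplicity of the chain at $v_l$ is the part of $\kappa$ coming from graphs that use the label $l$. The remaining part does not involve $v_l$.

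We claim that this chain has no boundary. Only faces on which $g$ is injective matter. On such a face the ends of the free edge lie in different clusters, so the proofs of Lemma \ref{lem:types}(2) and Proposition \ref{prop:faces} apply unchanged. As in Theorem \ref{thm:flat}, all that survives the cancellation are the faces at which the two components of a disconnected graph pass each other. The relative vertical translation lies in $\ker g$. Along it these faces add up to a commutator, which $\pi$ annihilates. This proves the claim.

The multiplicity is therefore constant away from finitely many planes defined over the field generated by the other slopes. Every allowed $v_l$ avoids these planes.

\medskip
\emph{Step 2: averaging.} By Step 1 we may replace $\kappa$ by its expectation when the directions are those of independent standard Gaussian vectors $v_e\in\R^3$. Fix a connected graph of degree $d\ge2$ with legs of both colours, and fix an order of its legs on each strand. We show that the expected signed number of crossings with this order is zero.

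Let $\mathcal C$ be the manifold of triples $(\lambda,p,c)$ such that $\lambda\in(\R\setminus0)^E$ is a unit vector, $p\in\R^2$, and $c\in Y/\R\partial$ has its legs in the given order. It has dimension $3E$. Define
\[
\psi:\mathcal C\to(\R^3)^E,\qquad \psi=(c_e/\lambda_e)_e .
\]
For almost every $v$, the points of $\psi^{-1}(v)$ are the crossings in question, and there are at most two of them.

To compare signs, linearize the equations $c_e-\lambda_ev_e=0$ on the span of the $\partial/\partial\lambda_e$, of $p^\perp$ and of $Y/\R\partial$. The matrix is block triangular, with determinant $\pm\ell_\Gamma(p^\perp)\prod v_e^x$, where $v_e^x$ is the first coordinate of $v_e$. This span and the tangent space of $\mathcal C$ are both complementary to the scaling vector $(\lambda,p,c)$, and their orientations differ by a fixed sign. Also $x_e=\lambda_ev_e^x$. So the Jacobian of $\psi$ has the sign of $\ell_\Gamma(p^\perp)\prod x_e$, up to a factor that depends only on the orthant of $\lambda$.

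The expectation is thus a signed sum, over the orthants, of integrals of the pullback by $\psi$ of the Gaussian volume form. These integrals converge absolutely, because almost every point has at most two preimages.

We integrate first over the horizontal coordinates. The $x$-coordinates of $p$ and of the trivalent vertices determine a vector $(x_e)$ in a subspace $B\subset\R^E$ of dimension $T+1$. The Gaussian volume form of $\R^E$, integrated over the moving subspace $\lambda^{-1}B$, gives a form $\omega$ in $\lambda$. Its degree is $E-T-1=d-1\geq1$. The $y$-coordinates give the same form. So it is enough to prove $\omega\wedge\omega=0$.

Let the columns of $f$ and $h$ be local orthonormal frames of $\lambda^{-1}B$ and of its orthogonal complement. Put $D=\operatorname{diag}(d\lambda_e/\lambda_e)$ and
\[
\theta=h^{\mathsf T}df=-h^{\mathsf T}Df .
\]
Up to sign, $\omega$ is the mean of $\bigwedge_j\bigl(\sum_a\theta_{ja}\zeta_a\bigr)$ over a standard Gaussian vector $\zeta$. This is zero if $d-1$ is odd. Otherwise Wick's formula identifies it with the Pfaffian of $\Omega=\theta\wedge\theta^{\mathsf T}$. Since $ff^{\mathsf T}=1-hh^{\mathsf T}$ and $D\wedge D=0$, we have
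\[
\Omega=-\Theta\wedge\Theta,\qquad \Theta=h^{\mathsf T}Dh .
\]
A positive even power of a matrix of $1$-forms has trace zero. So $\operatorname{tr}\Omega^k=0$ for all $k\geq1$, and Newton's identities give $\omega\wedge\omega=\det\Omega=0$.
\end{proof}

\section{The associator}

\subsection{Definition of the associator}

Order the field $\Q(s_1,u_1,s_2,u_2,\dots)$ by
\[
1\ll s_1\ll u_1\ll s_2\ll u_2\ll\cdots .
\]
The sign of a polynomial is then the sign of its lexicographically leading coefficient.

A \emph{numbered graph} is a unitrivalent graph without loops, with a leg in each component. Its legs are coloured $1,2,3$. Its edges are numbered $1,\dots,E$, and edge $k$ carries two signs $\epsilon_k,\epsilon'_k$. Choose edge orientations and cyclic orders.

To each connected component we attach a square linear system. Place its legs of colours $1,2,3$ on the vertical lines through
\[
(0,0),\qquad(\tau,0),\qquad(1,0),
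\]
and give one chosen leg height $0$. The unknowns are $\tau$, the other heights, and the coordinates of the trivalent vertices. List them as the half-edges are listed in Section 3.3, with $\tau$ in the place of the chosen leg. For each edge $k$ of the component, with vector $(x_k,y_k,z_k)$, impose
\begin{equation}\label{system}
y_k-\epsilon_ks_kx_k=0,\qquad z_k-\epsilon'_ku_kx_k=0 .
\end{equation}

\begin{definition}\label{def:Phi}
A numbered graph $\Gamma$ is \emph{admissible} if, for each component, the system (\ref{system}) has nonzero determinant and its solution has $0<\tau<1$, all $x_k\neq0$, and distinct heights for legs of equal colour.

In that case order the legs on each strand upwards, first by the value of $\tau$ for their component and then by height. Let $[\Gamma]\in\A(3)$ be the resulting diagram. Let $\sgn\Gamma$ be the sign of the product of all the determinants and all the $x_k$. Set
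\[
\Phi=\sum_{\Gamma\ \mathrm{admissible}}\frac{\sgn\Gamma}{8^{E}\,E!}\;[\Gamma],
\]
summed over isomorphism classes of numbered graphs, including the empty one.
\end{definition}

The product $\sgn\Gamma\,[\Gamma]$ does not depend on the auxiliary choices. We will see in Section \ref{sec:pent} that different components have different values of $\tau$. By Cramer's rule, every test in the definition is decided by leading coefficients of integer polynomials.

\begin{remark}
In degree two only the tripod with legs $1,2,3$ occurs. Let $a,b,c$ be the signed slopes $\pm s_k$ of its edges. Orient the edges towards the centre and use the cyclic order $(1,2,3)$, so that the diagram is $-[t^{1,2},t^{2,3}]$. The determinant is $b(a-c)$, the product of the $x_k$ has the sign of $b(c-a)$, and
\[
\tau=\frac{a^{-1}-b^{-1}}{a^{-1}-c^{-1}} .
\]
So $\sgn\Gamma=-1$, and the graph is admissible exactly when $b^{-1}$ lies between $a^{-1}$ and $c^{-1}$. This holds for one third of the $3!\cdot4^3$ numbered tripods. We obtain the expected term
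\[
\Phi=1+\tfrac1{24}[t^{1,2},t^{2,3}]+\cdots .
\]
\end{remark}

\begin{theorem}\label{thm:main}
The series $\Phi$ is an even associator with rational coefficients.
\end{theorem}

The proof occupies the next two sections.

\subsection{The pentagon and the hexagons}\label{sec:pent}

Take $M=4$ and $V_k=\{(1,\pm s_k,\pm u_k)\}$. Here $s_1,u_1,\dots,s_N,u_N$ are now algebraically independent real numbers. We let them increase so fast that each of the finitely many polynomials used below has the sign of its leading coefficient.

Consider the path $((0,0),(\tau,0),(1,0))$ for $\eta\le\tau\le1-\eta$. We take $\eta$ rational and so small that the path contains all crossings with $0<\tau<1$. This path is good, so graphs with disjoint labels are crossed at different times. Expand its holonomy. For each set of $E$ labels we get a sum over the admissible numbered graphs with $E$ edges. This sum is the same for all sets of $E$ labels, because the signs depend only on the order of the labels. The squarefree monomials of degree $E$ in the $\varepsilon_k$ add up to $\sigma^E/E!$, and $E+U=3d$. Therefore the holonomy is
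\[
\sum_d\sigma^{3d}\,\Phi_d ,
\]
where $\Phi_d$ is the part of $\Phi$ of degree $d$.

The same argument applies to the half turn in which $p_2-p_1$ runs from $(1,0)$ through $(0,1)$ to $(-1,0)$. Its holonomy is $\sum\sigma^{3d}R_d$ for a series $R=1+t/2+\cdots\in\A(2)$ that does not depend on $N$.

The substitution $\sum x_d\mapsto\sum\sigma^{3d}x_d$ respects products and all operations on diagrams. It is injective in degrees $d\le N/3$. As $N$ is arbitrary, identities between these holonomies give the same identities for $\Phi$ and $R$.

\begin{proposition}\label{prop:eqs}
The pair $(\Phi,R)$ satisfies (\ref{pent}), (\ref{hex1}) and (\ref{hex2}). Moreover, $Q=R^{2,1}R$ satisfies
\begin{equation}\label{central}
\Phi\;Q^{1,2}Q^{12,3}=Q^{2,3}Q^{1,23}\;\Phi .
\end{equation}
\end{proposition}

\begin{proof}
Represent a parenthesized word by points on the $x$-axis, with inner gaps much smaller than outer ones. We first check that two such representatives of the same word lie on the same side of every wall.

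On collinear configurations, each $\ell_\Gamma$ is a nonzero linear form in the gaps, by Lemma \ref{lem:wall}(3). If the word orders all gaps by size, the sign is that of the coefficient of the largest gap that occurs. Among words with at most four letters, the only other case is $(12)(34)$. If the middle gap occurs in $\ell_\Gamma$, it determines the sign. If it does not, Lemma \ref{lem:wall}(3) shows that $\Gamma$ has legs only on $1,2$ or only on $3,4$. Then $\ell_\Gamma$ is a multiple of one gap. So in all cases a change of representative has holonomy $1$.

By Proposition \ref{prop:cable}, each factor in the four equations is the holonomy of the corresponding rebracketing or counterclockwise turn. The two sides of (\ref{pent}) are paths in the convex set of ordered collinear configurations. The two sides of each hexagon are the same braid. Equation (\ref{central}) expresses that a full rotation of the plane commutes, up to homotopy, with a rebracketing. Now apply Theorem \ref{thm:flat}.
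\end{proof}

\subsection{Symmetries and the braiding}

\begin{lemma}\label{lem:sym}
We have
\[
R^{2,1}=R=SR,\qquad \Phi^{3,2,1}=\Phi^{-1},\qquad \bar\Phi=\Phi .
\]
\end{lemma}

\begin{proof}
Each sign change of the coordinates of $\R^3$ permutes the four lines spanned by $V_k$. It therefore acts on graphs and their realizations. We count the rows and columns of the matrix of $\ell_\Gamma$ that change sign.

The rotation $(x,y)\mapsto(-x,-y)$ changes $E$ rows and $2T$ columns, and it reverses all $E$ numbers $x_e$. So it preserves the holonomy. This gives $R^{2,1}=R$ and $\Phi^{3,2,1}=\Phi^{-1}$.

The reflection $y\mapsto-y$ changes $E$ rows and $T$ columns, and $E-T=d$. So the reflected path has holonomy $\bar Z$. This gives $\bar\Phi=\Phi$ and $\bar R=(R^{2,1})^{-1}=R^{-1}$.

The reflection $z\mapsto-z$ fixes the path and reverses the order of the legs. It changes $E$ rows and $T+U-1$ columns. Since $T+U$ is even and $E+U=3d$, the sum $a$ of the signed weights crossed at any one time satisfies $Sa=-\bar a$. As $a^2=0$ and $S$ reverses products, we get $SZ=\bar Z^{-1}$. Hence $SR=\bar R^{-1}=R$.
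\end{proof}

\begin{proposition}
$R=e^{t/2}$.
\end{proposition}

\begin{proof}
We have $Q=R^2$, so it is enough to show $Q=e^t$. Suppose not, and let $\rho$ be the nonzero part of $Q-e^t$ of lowest degree. Lemma \ref{lem:sym} gives $\rho^{2,1}=\rho=S\rho$. Proposition \ref{prop:twist} gives $\pi(\rho)=0$. Up to terms of higher degree,
\begin{align*}
Q^{1,2}Q^{12,3}&=\exp(t^{1,2}+t^{1,3}+t^{2,3})+\rho^{1,2}+\rho^{12,3},\\
Q^{2,3}Q^{1,23}&=\exp(t^{1,2}+t^{1,3}+t^{2,3})+\rho^{2,3}+\rho^{1,23}.
\end{align*}
The exponential is central, so (\ref{central}) gives $\rho^{1,2}+\rho^{12,3}=\rho^{2,3}+\rho^{1,23}$. By Lemma \ref{lem:cocycle}, $\rho=0$, a contradiction.
\end{proof}

Two conditions remain. Each factor of a holonomy has the form $1+a=\exp a$, with $a$ a multiple of a connected diagram. Hence $\Phi$ is group-like. Finally, suppose that a wall graph has legs on only two strands. On the path defining $\Phi$, its form $\ell_\Gamma$ is a nonzero multiple of the distance between those strands, so its wall is not crossed. Every nonempty admissible graph therefore has legs on all three strands, and deleting any strand turns $\Phi$ into $1$.

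Together with Proposition \ref{prop:eqs} and Lemma \ref{lem:sym}, this proves Theorem \ref{thm:main}.

\end{document}
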